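\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{case}{Case}

\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\0}{\mathbf{0}}
\newcommand{\res}{\mathbin{\upharpoonright}}
\newcommand{\cat}{{}^\frown}
\newcommand{\FS}{\operatorname{FS}}
\newcommand{\FU}{\operatorname{FU}}
\newcommand{\Lim}{\operatorname{Lim}}
\newcommand{\RCA}{\mathsf{RCA}_0}
\newcommand{\ACA}{\mathsf{ACA}_0}
\newcommand{\ACAp}{\mathsf{ACA}_0^+}
\newcommand{\HT}{\mathsf{HT}}

\begin{document}

\title{Hindman's theorem and arithmetical sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Blass, Hirst, and Simpson showed in 1987 that Hindman's finite sums theorem implies $\ACA$ and is provable in $\ACAp$. Its exact strength has since been one of the main open problems of reverse mathematics. We show that it is equivalent to $\ACAp$, already for two colors. More precisely, there is a computable partition of the positive integers into two parts such that $\emptyset^{(\omega)}$ is arithmetical in every infinite set whose finite sums all lie in one part. In particular, no such set is arithmetical. The partition is defined from a tower of circle-valued sums over the gaps in the binary expansion of a number, in which each level recovers one more Turing jump than the level below it.
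\end{abstract}

\maketitle

\section{Introduction}

A finite partition of $\omega$ has little control over what can be computed from the infinite subsets of its parts. This theme runs through much of computable combinatorics, and the following results give three precise versions of it.

\begin{theorem}[Dzhafarov and Jockusch \cite{DJ}]
For each non-computable set $C$, every finite partition of $\omega$ has a part with an infinite subset that does not compute $C$.
\end{theorem}

\begin{theorem}[Dzhafarov \cite{Dzhafarov}]
For a suitable sequence of sets $\vec R$, every finite partition of $\omega$ arithmetical in $\vec R$ has a part with an infinite subset computing no $\vec R$-cohesive set.
\end{theorem}

\begin{theorem}[Monin and Patey \cite{MP}]\label{theorem_MP}
For each non-arithmetical set $C$, every finite partition of $\omega$ has a part with an infinite subset in which $C$ is not arithmetical.
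\end{theorem}

\noindent Here we ask how much of this weakness survives when the subset must lie in one part together with all of its finite sums.

For a set $H$ of positive integers, let $\FS(H)$ be the set of sums of non-empty finite subsets of $H$. Hindman's theorem \cite{Hindman} says that every finite coloring of the positive integers has a \emph{solution}, that is, an infinite $H$ such that $\FS(H)$ is monochromatic. Blass, Hirst, and Simpson \cite{BHS} proved that every computable coloring has a solution computable from $\emptyset^{(\omega+2)}$, and they built a computable coloring all of whose solutions compute $\emptyset'$. Further difficult colorings were found by Towsner \cite{Towsner} and by Liao \cite{Liao}, whose example has no $\Pi^0_3$ solution. Whether the solutions can be bounded anywhere in the arithmetical hierarchy was left open (see the introduction to \cite{DJSW}). Our main result is that they cannot.

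\begin{theorem}\label{theorem_main}
For every set $X$ there is an $X$-computable $2$-coloring of the positive integers such that $X^{(\omega)}$ is arithmetical in $X \oplus H$ for every solution $H$. In particular, some computable $2$-coloring has no arithmetical solution.
\end{theorem}

\noindent So the analogue of Theorem \ref{theorem_MP} for finite sums fails, even for computable partitions. The words ``arithmetical in'' cannot be replaced by ``computable from'': Liu and Patey \cite{LP} recently showed that for each non-arithmetical $C$, every arithmetical coloring has a solution that does not compute $C$.

The question owes much of its interest to reverse mathematics, for which our reference is Simpson \cite{Simpson}.

\begin{definition}
The following are formulated in second-order arithmetic.
\begin{enumerate}
\item $\HT_r$: Every $r$-coloring of the positive integers has a solution.
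\item $\HT$: For all $r$, $\HT_r$ holds.
\item $\ACAp$: The system $\ACA$, together with the statement that $X^{(\omega)}$ exists for every set $X$.
\end{enumerate}
\end{definition}

\begin{theorem}[Blass, Hirst, and Simpson \cite{BHS}]\label{theorem_BHS}
$\ACAp$ proves $\HT$, and $\HT_2$ implies $\ACA$ over $\RCA$.
\end{theorem}

\noindent A short proof of the second statement is given by Carlucci, Ko{\l}odziejczyk, Lepore, and Zdanowski \cite{CKLZ}. Closing the gap between the two bounds is Question 9 in Montalb\'an's list of open problems \cite{Montalban}. The proof of Theorem \ref{theorem_main} can be carried out in $\ACA$, and shows that the upper bound is exact.

\begin{theorem}\label{theorem_reversal}
Over $\RCA$, both $\HT_2$ and $\HT$ are equivalent to $\ACAp$.
\end{theorem}

Two further theorems are proved in $\ACAp$ in \cite{BHS}. One is the iterated Hindman theorem, which treats countably many colorings at once. The other is the Auslander--Ellis theorem, that every point of a compact dynamical system is proximal to a uniformly recurrent point. Each implies $\HT$ over $\ACA$, the latter by the argument of Furstenberg and Weiss \cite{FW}. Their strength is therefore determined as well.

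\begin{corollary}
Over $\ACA$, the iterated Hindman theorem and the Auslander--Ellis theorem are each equivalent to $\HT$, and to $\ACAp$.
\end{corollary}

Our starting point is the coloring of Blass, Hirst, and Simpson, which counts, modulo $2$, certain gaps in the binary expansion of a number. We instead label each gap by a point of the circle and add the labels. The resulting sums are used to compute new labels, and so on. When two numbers far apart are added, the label of the new gap between them carries the information we want. The difficulty is that the labels of the old gaps change too, and these changes could cancel that information. Lemma \ref{lemma_decoding}, the main ingredient, supplies labels that recover a Turing jump while keeping the changes summable. A separate argument lets a single $2$-coloring control all the levels at once. It uses the dynamical view of Hindman's theorem from \cite{FW}, and the classical device, familiar from Furstenberg's work on skew products \cite{Furstenberg}, of studying a circle extension through the rotations that preserve an invariant object.

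\section{Proofs of Theorems \ref{theorem_main} and \ref{theorem_reversal}}

A \emph{block} is a non-empty finite subset of $\omega$. We identify the block $a$ with the positive integer $\sum_{n \in a} 2^n$. A \emph{gap} of $a$ is a pair $s<t$ of consecutive elements of $a$. Write $a<b$ if $\max a < \min b$. A \emph{block sequence} is an infinite sequence $Y$ of blocks increasing under $<$, and $\FU(Y)$ is the set of non-empty finite unions of its members. Every infinite $H$ computes a block sequence $Y$ with $\FU(Y) \subseteq \FS(H)$, because any $2^n$ integers have a non-empty subset whose sum is divisible by $2^n$.

Let $\T = \mathbb{R}/\mathbb{Z}$, and let $\|u\|$ be the distance from $u \in \T$ to $0$. We identify sets with elements of $2^\omega$, and number the Turing functionals so that $\Phi_0$ never halts. Thus $0 \notin f'$ for every $f$. A \emph{parameter} is a finite set $E \subseteq \omega$ with $0 \in E$.

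\subsection{Proof of Theorem \ref{theorem_main}}

The labels come from the following lemma, which is proved in Section \ref{section_lemma}. One should think of $\gamma(f)$ as a code for $f$ and $f'$, and of $\varphi_E(s,t,u)$ as an attempt to produce the code of $f' \res s$ from an approximation $u$ to $\gamma(f)$.

\begin{lemma}\label{lemma_decoding}
There exist a computable sequence of positive rationals $\eta_s$ with $\eta_{s+1} \leq \eta_s/2$, a map $\gamma : 2^{\leq\omega} \to \T$, and uniformly computable continuous maps $\varphi_E(s,t,\cdot) : \T \to \T$, for parameters $E$ and numbers $s<t$, with the following properties.
\begin{enumerate}
\item On finite strings, $\gamma$ is injective and has rational values. Each $\varphi_E(s,t,\cdot)$ has rational values at rational points. All these values can be computed exactly. For each $f \in 2^\omega$ we have $\gamma(f) = \lim_n \gamma(f \res n)$.
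\item If $q \in \T$ and $s!\,q = 0$, then $\varphi_E(s,t,u+q) = \varphi_E(s,t,u)$.
\item Suppose $E \cap f' = \emptyset$ and $s<t\leq n$. For all $u,\tilde u \in \T$,
\[
\|\tilde u - u - \gamma(f) + \gamma(f \res n)\| \leq 2\eta_t \implies \|\varphi_E(s,t,\tilde u) - \varphi_E(s,t,u)\| \leq \eta_s.
\]
\item Suppose $t_i \to \infty$ and $u_i \to \gamma(f)$. Then there are a parameter $E$ with $E \cap f' = \emptyset$ and an infinite set $I$ such that for every $s$,
\[
\lim_{i \in I} \varphi_E(s,t_i,u_i) = \gamma(f' \res s).
\]
\end{enumerate}
\end{lemma}

Fix $X$. The parameter in (4) cannot be known in advance, so we try them all. Computably assign to each $k \geq 1$ a number $k^- < k$ and a parameter $E_k$, so that every pair consisting of a number and a parameter is assigned to some $k$.

\begin{definition}\label{definition_system}
Let $\Omega$ be the countable power of $\T$ whose points $v$ have coordinates $x_k(v)$ and $\ell_{k,s}(v)$, for $k,s \in \omega$. Let $\0$ be the point with all coordinates $0$. For $n \in \omega$, define $T_n : \Omega \to \Omega$ by
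\[
x_k(T_n v) = x_k(v) - \ell_{k,n}(v)
\]
and
\[
\ell_{k,s}(T_n v) =
\begin{cases}
\gamma(X \res s) & \text{if $s<n$ and $k = 0$},\\
\varphi_{E_k}(s,n,x_{k^-}(T_n v)) & \text{if $s<n$ and $k \geq 1$},\\
0 & \text{if $s \geq n$}.
\end{cases}
\]
For a block $a = \{n_1 < \cdots < n_r\}$, let $T_a = T_{n_1} \circ \cdots \circ T_{n_r}$.
\end{definition}

The space $\Omega$ is compact and metrizable, each $T_a$ is continuous, and $T_{a \cup b} = T_a T_b$ when $a<b$. Writing $a_{\geq t}$ for $a \cap [t,\infty)$, the definition gives
\begin{equation}\label{eq_sum}
x_k(T_a v) = x_k(v) - \ell_{k,\max a}(v) - \sum_{(s,t) \text{ a gap of } a} \ell_{k,s}(T_{a_{\geq t}} v),
\end{equation}
and, for $k \geq 1$ and $s < \min b$,
\begin{equation}\label{eq_label}
\ell_{k,s}(T_b v) = \varphi_{E_k}(s,\min b, x_{k^-}(T_b v)).
\end{equation}

The color of a block $a$ will be a single bit extracted from the values $x_k(T_a\0)$. For $d \geq 1$, let $N_d$ be the least prime greater than $8^d$. Define $\Psi_d : \T^d \to \T$ by
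\[
\Psi_d(u_0,\ldots,u_{d-1}) = \sum_{i<d} \psi_{d,i}(u_i),
\]
where $\psi_{d,i}(u) = \min\{1, N_d u/8^{i+1}\} \bmod 1$ for $u \in [0,1)$. These maps are continuous.

\begin{lemma}\label{lemma_spread}
Let $u,q \in \T^d$, with $q$ of order $N_d$. Then every open half-circle contains $\Psi_d(u+nq)$ for some $n < N_d$.
\end{lemma}

\begin{proof}
Let $i$ be greatest with $q_i \neq 0$. The coordinates $h$ with $q_h = 0$ contribute a constant $\alpha$ to $\Psi_d(u+nq)$. For every other $h$, the points $u_h + nq_h$ for $n < N_d$ are distinct and equally spaced, so $\psi_{d,h}$ is non-zero at no more than $8^{h+1}$ of them. Hence
\[
\Psi_d(u+nq) = \alpha + \psi_{d,i}(u_i+nq_i)
\]
for all but at most $\sum_{h<i} 8^{h+1} < 8^{i+1}/7$ values of $n$. Exactly $8^{i+1}$ of the points $u_i + nq_i$ lie in $[0,8^{i+1}/N_d)$, and $\psi_{d,i}$ sends these to equally spaced points of $\T$. So the right side lies in the given half-circle for at least $8^{i+1}/2 - 1 > 8^{i+1}/7$ values of $n$.
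\end{proof}

\begin{definition}\label{definition_coloring}
Given a block $a$ with $\min a \geq N_1$, let $d = d(a)$ be greatest such that $N_d \leq \min a$. Let $c(a) = 0$ if
\[
\Psi_d(x_0(T_a\0),\ldots,x_{d-1}(T_a\0)) \in [0,1/2),
\]
and let $c(a) = 1$ otherwise. If $\min a < N_1$, let $c(a) = 0$.
\end{definition}

By Lemma \ref{lemma_decoding}(1), $c$ is $X$-computable. Fix a block sequence $Y$ such that $c$ is constant on $\FU(Y)$. We must show that $X^{(\omega)}$ is arithmetical in $X \oplus Y$. We first use $Y$ to find a special point $y \in \Omega$, and then show that $y$ codes all the finite jumps of $X$. The definability of the objects involved is checked in Section \ref{section_formal}.

Let $U_n = \{a \in \FU(Y) : \min a \geq n\}$. For $v \in \Omega$, let $\Lim(v)$ be the set of limits of convergent sequences $T_{a_i}v$ with $a_i \in U_i$. Define $\Lim(v,w) \subseteq \Omega^2$ in the same way, using the sequences $(T_{a_i}v,T_{a_i}w)$. These sets are non-empty and closed. If $w \in \Lim(v)$ then $\Lim(w) \subseteq \Lim(v)$, since for $a \in U_n$ the point $T_a w$ is a limit of points $T_{a \cup b}v$ with $a \cup b \in U_n$. The same holds for pairs.

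We need a version of the familiar construction of a minimal subsystem.

\begin{lemma}\label{lemma_minimal}
There is a non-empty closed $K \subseteq \Lim(\0)$ such that $\Lim(v) = K$ for all $v \in K$.
\end{lemma}

\begin{proof}
Let $O_0,O_1,\ldots$ list a basis of $\Omega$, and let
\[
D_{j,n} = \{v : T_a v \notin O_j \text{ for all } a \in U_n\}.
\]
Like $\Lim(\0)$, each $D_{j,n}$ is closed and contains $\Lim(v)$ whenever it contains $v$. Let $C_0 = \Lim(\0)$. Let $C_{j+1} = C_j \cap D_{j,n}$ for the least $n$ making this set non-empty, and let $C_{j+1} = C_j$ if there is no such $n$. Then $C = \bigcap_j C_j$ is non-empty. For each $j$, the statement $(\exists n)[v \in D_{j,n}]$ holds of all $v \in C$ or of none. Hence $\Lim(v)$ is the same set $K$ for all $v \in C$, and $K \subseteq C$.
\end{proof}

Fix such a $K$. By compactness, it has the following property:
\begin{equation}\label{eq_move}
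\text{for all $v,w,\tilde v \in K$ there is a $\tilde w \in K$ with $(\tilde v,\tilde w) \in \Lim(v,w)$.}
\end{equation}

\begin{definition}
Let $q \in \T^m$.
\begin{enumerate}
\item $q$ is \emph{rational} if all of its entries are.
\item A number $n$ is \emph{suitable} for $q$ if $n!\,q_i = 0$ for all $i < m-1$.
\item $v \sim_{q,n} w$ if $x_k(w) = x_k(v) + q_k$ and $\ell_{k,s}(w) = \ell_{k,s}(v)$ for all $k<m$ and $s \geq n$.
\item $v \sim_q w$ if $v \sim_{q,n} w$ for some $n$ suitable for $q$.
\end{enumerate}
\end{definition}

\noindent Note that $\sim_{q,n}$ is a closed relation, and that suitability places no restriction on the last entry of $q$.

\begin{lemma}\label{lemma_transport}
Suppose $v \sim_{q,n} w$, where $n$ is suitable for $q \in \T^m$, and let $(\tilde v,\tilde w) \in \Lim(v,w)$.
\begin{enumerate}
\item $T_a v \sim_{q,n} T_a w$ for every block $a$ with $\min a \geq n$.
\item $\tilde v \sim_{q,\tilde n} \tilde w$ for every $\tilde n$ suitable for $q$.
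\item If $q$ is rational, then $\tilde v \sim_{q \cat r} \tilde w$ for some $r \in \T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $t \geq n$. For $k<m$ we have $\ell_{k,t}(w) = \ell_{k,t}(v)$, and so $x_k(T_t w) = x_k(T_t v) + q_k$. By Lemma \ref{lemma_decoding}(2), the points $T_t v$ and $T_t w$ then agree in each coordinate $\ell_{k,s}$ such that
\begin{equation}\label{eq_agree}
k \leq m, \text{ and } s!\,q_i = 0 \text{ for all } i<k.
\end{equation}
In particular, $T_t v \sim_{q,n} T_t w$. Induction on the size of $a$ now gives (1), and shows that $T_a v$ and $T_a w$ agree in all the coordinates $\ell_{k,s}$ satisfying \eqref{eq_agree}. These equalities pass to $\tilde v$ and $\tilde w$. This gives (2), and also (3) with $r = x_m(\tilde w) - x_m(\tilde v)$.
\end{proof}

The next lemma is the only place where we use that $c$ is constant on $\FU(Y)$.

\begin{lemma}\label{lemma_rational}
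If $v,w \in K$ and $v \sim_q w$, then $q$ is rational.
\end{lemma}

\begin{proof}
Let $\Gamma_m$ be the set of $q \in \T^m$ such that $v \sim_q w$ for some $v,w \in K$. By \eqref{eq_move} and Lemma \ref{lemma_transport}(2), if $q \in \Gamma_m$ then for \emph{every} $v \in K$ and \emph{every} suitable $n$ there is a $w \in K$ with $v \sim_{q,n} w$. It follows that $\Gamma_m$ is closed under addition. Let
\[
F_m = \{r \in \T : 0^m \cat r \in \Gamma_{m+1}\}.
\]
This set is closed under addition. It is also topologically closed, since $K$ is compact and $0$ is suitable for every $0^m \cat r$.

Suppose $q \cat r \in \Gamma_{m+1}$ and $r$ is irrational. Some number is suitable for $q \cat r$, so $Nq = 0$ for some $N \geq 1$. Then $F_m$ contains the irrational $Nr$, and hence $F_m = \T$. It thus suffices to show that $F_m \neq \T$ for all $m$.

Observe first that every rational $q \in \Gamma_m$ has a rational extension in $\Gamma_{m+1}$. Indeed, $q \cat r \in \Gamma_{m+1}$ for some $r$ by Lemma \ref{lemma_transport}(3). If $r$ is irrational then $-r \in F_m$, and so $q \cat 0 \in \Gamma_{m+1}$.

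Now suppose $F_m = \T$. Choose a block $a$ of $Y$ with $d = d(a) > m$, and let $N = N_d$. Then $0^m \cat (1/N)$ belongs to $\Gamma_{m+1}$, so it has a rational extension in $\Gamma_d$. The order of this extension is divisible by $N$, so some multiple $q \in \Gamma_d$ of it has order exactly $N$. Fix $v \in K$. For each $n<N$, the number $N$ is suitable for $nq$, so there is a $w_n \in K$ with $v \sim_{nq,N} w_n$. Since $\min a \geq N$, Lemma \ref{lemma_transport}(1) gives
\[
x_k(T_a w_n) = x_k(T_a v) + nq_k \qquad (k<d).
\]
As $w_n \in \Lim(\0)$, the point $T_a w_n$ is a limit of points $T_{a \cup b}\0$ with $a < b \in \FU(Y)$. All of these blocks $a \cup b$ have the same color, and satisfy $d(a \cup b) = d$. Hence the $N$ values $\Psi_d(x_0(T_a w_n),\ldots,x_{d-1}(T_a w_n))$ lie in one closed half-circle. This contradicts Lemma \ref{lemma_spread}.
\end{proof}

\begin{lemma}\label{lemma_point}
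There are a point $y \in \Omega$ and blocks $a_i \in U_i$ such that $T_{a_i}\0 \to y$, and $x_k(T_{a_i}y) \to x_k(y)$ for every $k$.
\end{lemma}

\begin{proof}
Fix $v \in K$, and let $Q$ be the closed set $\{w \in K : (v,w) \in \Lim(v,\0)\}$. Since $v \in \Lim(\0)$, there is a $v_1$ with $(v_1,v) \in \Lim(v,\0)$, and $v_1 \in K$. Applying \eqref{eq_move} to this pair shows that $Q$ is non-empty. Also by \eqref{eq_move}, for each $w \in Q$ there is a $\tilde w \in Q$ with $(v,\tilde w) \in \Lim(v,w)$. Call any such $\tilde w$ a \emph{successor} of $w$.

We choose rationals $q_0,q_1,\ldots$ so that each of the closed sets
\[
Q_m = \{w \in Q : v \sim_{q \res j,\,n} w \text{ for all $j \leq m$ and all $n$ suitable for $q \res j$}\}
\]
is non-empty. We have $Q_0 = Q$. Given $q \res m$, take a successor $\tilde w$ of some element of $Q_m$. By Lemma \ref{lemma_transport}(3), $v \sim_{(q \res m) \cat r} \tilde w$ for some $r$, and $r$ is rational by Lemma \ref{lemma_rational}. If we set $q_m = r$, then any successor of $\tilde w$ lies in $Q_{m+1}$ by Lemma \ref{lemma_transport}(2). So we may let $q_m$ be the first rational, in some fixed enumeration, that makes $Q_{m+1}$ non-empty.

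Let $y \in \bigcap_m Q_m$, and choose $a_i \in U_i$ with $T_{a_i}v \to v$ and $T_{a_i}\0 \to y$. For each $k$ and all large $i$, Lemma \ref{lemma_transport}(1) gives $x_k(T_{a_i}y) = x_k(T_{a_i}v) + q_k$. The right side converges to $x_k(v) + q_k = x_k(y)$.
\end{proof}

Fix $y$ and the $a_i$ as in Lemma \ref{lemma_point}.

\begin{definition}\label{definition_codes}
An index $k$ \emph{codes} a set $f$ if:
\begin{enumerate}
\item $\ell_{k,s}(y) = \gamma(f \res s)$ for every $s$;
\item for every block $a$,
\[
\|x_k(T_a y) - x_k(T_a \0) - x_k(y) + \gamma(f \res \max a)\| \leq 2\eta_{\min a}.
\]
\end{enumerate}
\end{definition}

\begin{lemma}\label{lemma_jump}
The index $0$ codes $X$. If some index codes $f$, then some index codes $f'$.
\end{lemma}

\begin{proof}
For $s < \min b$ we have $\ell_{0,s}(T_b v) = \gamma(X \res s)$, whatever $v$ is. As $T_{a_i}\0 \to y$, this gives clause (1) for the index $0$. By \eqref{eq_sum}, the left side of clause (2) is then $0$.

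Suppose $j$ codes $f$. Put $a = a_i$ in clause (2) and let $i \to \infty$. The first two terms both converge to $x_j(y)$, so
\begin{equation}\label{eq_limit}
x_j(y) = \gamma(f).
\end{equation}
We may therefore apply Lemma \ref{lemma_decoding}(4) with $t_i = \min a_i$ and $u_i = x_j(T_{a_i}\0)$, obtaining $E$ and $I$. Choose $k$ with $k^- = j$ and $E_k = E$. We claim that $k$ codes $f'$. By \eqref{eq_label},
\[
\ell_{k,s}(y) = \lim_{i \in I} \ell_{k,s}(T_{a_i}\0) = \lim_{i \in I} \varphi_E(s,t_i,u_i) = \gamma(f' \res s),
\]
which is clause (1).

For clause (2), let $a$ be a block, $n = \max a$, and $(s,t)$ a gap of $a$. By \eqref{eq_limit} and clause (2) for $j$,
\[
\|x_j(T_{a_{\geq t}}y) - x_j(T_{a_{\geq t}}\0) - \gamma(f) + \gamma(f \res n)\| \leq 2\eta_t.
\]
So by \eqref{eq_label} and Lemma \ref{lemma_decoding}(3),
\[
\|\ell_{k,s}(T_{a_{\geq t}}y) - \ell_{k,s}(T_{a_{\geq t}}\0)\| \leq \eta_s.
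\]
Now subtract the instances of \eqref{eq_sum} for $v = y$ and $v = \0$. Since $\ell_{k,n}(y) = \gamma(f' \res n)$, we obtain
\[
\|x_k(T_a y) - x_k(T_a\0) - x_k(y) + \gamma(f' \res n)\| \leq \sum_{s \geq \min a} \eta_s \leq 2\eta_{\min a}. \qedhere
\]
\end{proof}

Since $\gamma$ is injective on strings, an index $k$ codes at most one set, which we call $f_k$. Whether $f_k$ is defined, and membership in $f_k$, are arithmetical in $X \oplus y$, uniformly in $k$. By Lemma \ref{lemma_jump} and induction, for each $j$ there is a sequence $k_0,\ldots,k_j$ such that $f_{k_0} = X$ and $f_{k_{i+1}} = f_{k_i}'$ for all $i<j$. Being such a sequence is a single arithmetical condition in $X \oplus y$, and every such sequence has $f_{k_j} = X^{(j)}$. Hence $X^{(\omega)}$ is arithmetical in $X \oplus y$. (This last step is the argument of Enderton and Putnam \cite{EP}.) We verify next that $y$ can be taken arithmetical in $X \oplus Y$, which completes the proof of Theorem \ref{theorem_main}.

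\subsection{Proof of Theorem \ref{theorem_reversal}}\label{section_formal}

By Theorem \ref{theorem_BHS}, it is enough to prove the following in $\ACA$: if the coloring $c$ defined from $X$ is constant on $\FU(Y)$, then $X^{(\omega)}$ exists. We check that the argument above is such a proof. Reading it in the $\omega$-model of sets arithmetical in $X \oplus Y$ then also gives the remaining claim about $y$.

We use the standard facts about compact metric spaces from \cite[Sections III.2 and IV.1]{Simpson}. Provably in $\ACA$, every sequence in such a space has a convergent subsequence, a decreasing sequence of non-empty closed sets has non-empty intersection, and points can be chosen from a sequence of non-empty closed sets. Moreover, non-emptiness of a closed set is an arithmetical property of its code.

Lemma \ref{lemma_decoding} is proved below by finite calculations and one extraction of a convergent subsequence in $2^\omega$. The maps $T_a$ and the coloring $c$ are computable from $X$. The set $\Lim(v)$ has a code arithmetical in $X \oplus Y \oplus v$, since its complement is the union of those $O_j$ for which $v \in \bigcup_n D_{j,n}$. The same goes for pairs. What remains is to check the recursions and inductions.

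In Lemma \ref{lemma_minimal}, $C_j$ is the intersection of the fixed set $\Lim(\0)$ with finitely many of the sets $D_{i,n}$. One application of arithmetical comprehension gives the set of all finite lists of pairs $(i,n)$ for which this intersection is non-empty. The sequence of the $C_j$ is recursive in that set.

In Lemma \ref{lemma_rational}, $q \in \Gamma_m$ holds exactly when, for some suitable $n$, the closed set $\{(v,w) \in K^2 : v \sim_{q,n} w\}$ is non-empty. This is arithmetical in $q$ and the code of $K$, uniformly in $m$. So taking multiples of an element of $\Gamma_m$, and extending a rational tuple to length $d$, need only arithmetical induction.

In Lemma \ref{lemma_point}, the set of finite sequences of rationals $q \res m$ for which $Q_m$ is non-empty exists by arithmetical comprehension. The sequence $q$ is recursive in it, and $y$ and the $a_i$ are then chosen once.

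Finally, the statement that a sequence $k_0,\ldots,k_j$ as above exists is arithmetical in $X \oplus y$. It therefore holds for all $j$ by Lemma \ref{lemma_jump} and arithmetical induction. Another arithmetical induction shows that $f_{k_j}$ does not depend on the choice of the sequence. The join of these sets over all $j$ exists by arithmetical comprehension, and is $X^{(\omega)}$.

\section{Proof of Lemma \ref{lemma_decoding}}\label{section_lemma}

For a finite string $\sigma$, let $\sigma'$ be the set of $e$ such that $\Phi^\sigma_e(e)$ halts in fewer than $|\sigma|$ steps. Then $\sigma \preceq \tau$ implies $\sigma' \subseteq \tau'$, and $f' = \bigcup_n (f \res n)'$. If $\sigma$ is non-empty, $\sigma^-$ denotes $\sigma$ without its last bit.

The idea is as follows. For each $e \notin f'$, the digits of $\gamma(f)$ mark a copy of the path $f$. Given a point near $\gamma(f)$, we follow the copy marked for $e = 0$. It agrees with $f$ for a long time, but may then go astray and enumerate some $e \notin f'$ into its jump. Before that can happen, the copy for $e$ must part from it. Either finitely many copies suffice to warn us in time of all such errors, or every error is preceded by very many partings. In the second case it is enough to stop with a small probability at each parting. The perturbation in (3) can create or remove only one parting, so it has only a small effect.

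We begin with the code. A \emph{position} is a pair $\pi = (\sigma,e)$, where $\sigma \in 2^{<\omega}$ and $e \leq |\sigma|$. Its \emph{depth} is $|\sigma|$. List the positions computably in order of non-decreasing depth, and let $\pi^+$ be the position following $\pi$. Define integers $M_\pi$ and rationals $\eta_d$ by simultaneous recursion, starting from $M_{(\emptyset,0)} = 1$ and $\eta_0 = 1$. For $\pi$ of depth $d$, let
\[
M_{\pi^+} = \frac{200\,(d+1)!}{\eta_d}\, M_\pi, \qquad \eta_{d+1} = \frac{\eta_d}{400 \max\{M_\varpi : \varpi \text{ has depth } d\}}.
\]
Each $1/\eta_d$ is an integer. So for $\pi$ of depth $d$, the ratio $M_{\pi^+}/M_\pi$ is an even integer, $d!$ divides $M_\pi$, and
\begin{equation}\label{eq_constants}
M_\pi/M_{\pi^+} \leq \eta_d/200, \qquad 2\eta_t M_\pi \leq \eta_d/200 \quad \text{for all } t>d.
\end{equation}

For $\rho \in 2^{\leq\omega}$, let the \emph{digit} $g_{(\sigma,e)}(\rho)$ be $1$ if $\sigma \preceq \rho$ and $e \notin \rho'$, and $0$ otherwise. Let
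\[
\gamma(\rho) = \sum_\pi \frac{g_\pi(\rho)}{2M_\pi}.
\]
This is a real number in $[0,1]$, which we also regard as a point of $\T$. When it is multiplied by $M_\pi$, the terms before $\pi$ become integers. Hence, for $\pi$ of depth $d$,
\begin{equation}\label{eq_digit}
M_\pi\gamma(\rho) \equiv g_\pi(\rho)/2 + \theta \pmod 1, \qquad \text{where } 0 \leq \theta \leq \eta_d/200.
\end{equation}
So $\gamma(\rho) \in \T$ determines the digits, and the digits $g_{(\sigma,0)}(\rho)$ determine $\rho$. A finite string has only finitely many non-zero digits, and $g_\pi(f \res n) = g_\pi(f)$ for all large $n$. This proves the assertions about $\gamma$ in (1).

Digits are read off by the function $\chi : \T \to [0,1]$ given by
\[
\chi(u) = \min\{1,\max\{0,4\|u\| - 1/2\}\}.
\]
It is $4$-Lipschitz, equals $0$ when $\|u\| \leq 1/8$, equals $1$ when $\|u\| \geq 3/8$, and satisfies $\chi(u+1/2) = 1-\chi(u)$.

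\begin{definition}
An \emph{array} is a function $\beta$ from the positions to $[0,1]$.
\begin{enumerate}
\item For $u \in \T$, the array $\beta_u$ is given by $\beta_u(\sigma,e) = \chi(M_{(\sigma,e)}u)$ if $e \notin \sigma'$, and $\beta_u(\sigma,e) = 0$ if $e \in \sigma'$.
\item For an array $\beta$, a parameter $E$, and a string $\sigma$, let
\[
p_E(\sigma) = \max\Big\{0,\ 1 - 2\max_{\tau,e} |\beta(\tau,e) - \delta_{\sigma\tau}|\Big\}.
\]
Here $\delta$ is the Kronecker symbol, and the inner maximum is over all positions $(\tau,e)$ with $|\tau| = |\sigma|$ and $e \in E$.
\item For an array $\beta$ and a non-empty string $\sigma$, let
\[
\Delta(\sigma) = \max_{e<|\sigma|} |\beta(\sigma,e) - \beta(\sigma^-,e)|.
\]
\end{enumerate}
\end{definition}

\noindent If $p_E(\sigma)>0$, then $\beta(\sigma,e) > 1/2$ for all $e \in E$ with $e \leq |\sigma|$. Since $0 \in E$, at most one string of each length has $p_E(\sigma)>0$.

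\begin{definition}
Fix a parameter $E$ and numbers $s<t$. The \emph{walk} of an array $\beta$ is the following finite random process, with steps $d = s,\ldots,t-1$.
\begin{enumerate}
\item At step $s$, it moves to the string $\sigma$ of length $s$ with probability $P(\sigma) = p_E(\sigma)$.
\item At step $d>s$, it moves from its current string to the immediate extension $\sigma$ with probability
\[
P(\sigma) = p_E(\sigma)\big(1 - \eta_s\Delta(\sigma)/2\big).
\]
\end{enumerate}
At each step, it halts with the remaining probability. Its \emph{outcome} is the last string it visits, or the empty string if it visits none. Let $\varphi_E(s,t,u)$ be the expected value of the real number $\gamma(\tau' \res s)$, taken modulo $1$, where $\tau$ is the outcome of the walk of $\beta_u$.
\end{definition}

These functions are continuous and uniformly computable, with exactly computable rational values at rational points. This completes (1). The walk consults only positions of depth at least $s$, and $s!$ divides $M_\pi$ for all of these. This gives (2).

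\medskip

To prove (3), fix $E,f,s,t,n,u,\tilde u$ as in its hypothesis. Since $\gamma$ has values in $[0,1]$, it suffices to couple the walks of $\beta_u$ and $\beta_{\tilde u}$ so that their outcomes differ with probability at most $\eta_s$. Only positions of depth less than $t$ are relevant.

Call such a position $(\sigma,e)$ \emph{flipped} if $\sigma \prec f$ and $e \in f' \setminus (f \res n)'$. As $t \leq n$, these are exactly the relevant positions at which the digits of $f$ and $f \res n$ differ, and each of them has $e \notin \sigma'$. Let $\hat\beta$ be the array equal to $1-\beta_u$ at the flipped positions and to $\beta_u$ elsewhere. We compare both walks with that of $\hat\beta$.

First consider $\beta_u$ and $\hat\beta$. They give the same function $p_E$, because $E \cap f' = \emptyset$. So there is a single chain of strings along which both walks must move. They give the same value of $\Delta(\sigma)$ when $\sigma \prec f$, since then $(\sigma,e)$ and $(\sigma^-,e)$ are flipped together or not at all. They also give the same value when $\sigma^- \not\prec f$, since then neither position is flipped. At most one string on the chain satisfies $\sigma^- \prec f$ and $\sigma \not\prec f$, and there the two values of $P(\sigma)$ differ by at most $\eta_s/2$. So these two walks can be coupled to differ with probability at most $\eta_s/2$.

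Now consider $\hat\beta$ and $\beta_{\tilde u}$. Let $\pi$ have depth $d<t$. By \eqref{eq_constants} and \eqref{eq_digit}, the point $M_\pi(\tilde u - u)$ is within $\eta_d/100$ of $1/2$ if $\pi$ is flipped, and within $\eta_d/100$ of $0$ if not. Hence
\[
|\beta_{\tilde u}(\pi) - \hat\beta(\pi)| \leq \eta_d/25.
\]
For $\sigma$ of length $d$, the two values of $p_E(\sigma)$ therefore differ by at most $2\eta_d/25$. If $d>s$, the two values of $\eta_s\Delta(\sigma)/2$ differ by at most $\eta_{d-1}/25$. At most two strings of each length have $P(\sigma)>0$ for one array or the other. Coupling the walks one step at a time, the probability that they ever differ is at most the sum over all $\sigma$ of the discrepancies in $P(\sigma)$. This sum is at most
\[
2\sum_{d \geq s} \frac{3\eta_d}{25} \leq \frac{12\eta_s}{25} < \frac{\eta_s}{2}.
\]
Together, the two comparisons give (3).

\medskip

To prove (4), let $t_i \to \infty$ and $u_i \to \gamma(f)$. Write $\beta_i$ for $\beta_{u_i}$, and $\Delta_i$ for the associated function $\Delta$. By \eqref{eq_digit} and the choice of $\chi$, for each position $\pi$ we have
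\begin{equation}\label{eq_eventual}
\beta_i(\pi) = g_\pi(f) \quad \text{for all large } i.
\end{equation}
For $m \in \omega$, let $E(m)$ be the parameter $\{e \leq m : e \notin f'\}$. Let $\lambda_i(m)$ be the longest string of length less than $t_i$ all of whose initial segments $\sigma$ have $p_{E(m)}(\sigma)>0$ in the array $\beta_i$. By \eqref{eq_eventual}, for all $m$ and $d$, the string $\lambda_i(m)$ is defined and extends $f \res d$ once $i$ is large. If $m \leq e$ then $\lambda_i(e) \preceq \lambda_i(m)$ whenever both are defined. Moreover, for each $e \notin f'$ and all large $i$,
\begin{equation}\label{eq_safe}
\beta_i(\lambda_i(e),e) > 1/2, \quad \text{and hence} \quad e \notin \lambda_i(e)'.
\end{equation}

Fix $m$ and $s$, and let $\tau_i$ be the outcome of the walk of $\beta_i$ for $E(m)$, $s$, and $t_i$. By \eqref{eq_eventual}, for each $d \geq s$ and all large $i$, this walk reaches $f \res d$ with probability $1$. So for large $i$, with probability $1$, we have $\tau_i \preceq \lambda_i(m)$, and $\tau_i'$ contains every element of $f'$ below $s$. It remains to choose $m$ and $I$, independently of $s$, so that
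\begin{equation}\label{eq_goal}
\lim_{i \in I} \Pr[e \in \tau_i'] = 0 \quad \text{for every } e \notin f'.
\end{equation}
Then $\tau_i' \res s = f' \res s$ with probability tending to $1$, and (4) holds with $E = E(m)$.

Choose an infinite $I$ such that for all $m$ and $e$, the truth value of $e \in \lambda_i(m)'$ is eventually constant for $i \in I$. From now on, $i$ ranges over $I$. There are two cases.

\begin{case}
There is an $m$ such that each $e \notin f'$ lies outside $\lambda_i(m)'$ for all large $i$.
\end{case}

\noindent This $m$ satisfies \eqref{eq_goal}, because $\tau_i \preceq \lambda_i(m)$.

\begin{case}
For every $m$, some $e \notin f'$ lies in $\lambda_i(m)'$ for all large $i$.
\end{case}

\noindent We show that $m = 0$ satisfies \eqref{eq_goal}. Fix $s$, a number $e_0 \notin f'$, and an arbitrary $r$. By the case assumption, there are $e_1,\ldots,e_r \notin f'$ such that $e_{j+1} \in \lambda_i(e_j)'$ for all $j<r$ and all large $i$. The strings $\lambda_i(e_j)$ are all initial segments of $\lambda_i(0)$. So by \eqref{eq_safe}, for large $i$ we have
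\[
\lambda_i(e_r) \prec \cdots \prec \lambda_i(e_1) \prec \lambda_i(e_0) \preceq \lambda_i(0),
\]
and $\lambda_i(e_r)$ has length greater than $s,e_0,\ldots,e_r$. For each $j<r$, the value $\beta_i(\sigma,e_{j+1})$ exceeds $1/2$ at $\sigma = \lambda_i(e_{j+1})$ and is $0$ at $\sigma = \lambda_i(e_j)$. The values $\Delta_i(\sigma)$ for $\lambda_i(e_{j+1}) \prec \sigma \preceq \lambda_i(e_j)$ thus have sum greater than $1/2$. It follows that the probability that the walk reaches $\lambda_i(e_0)$ is at most
\[
\prod_{\lambda_i(e_r) \prec \sigma \preceq \lambda_i(e_0)} \big(1 - \eta_s\Delta_i(\sigma)/2\big) \leq \exp(-r\eta_s/4).
\]
If it does not reach this string, then $\tau_i \prec \lambda_i(e_0)$, and so $e_0 \notin \tau_i'$ by \eqref{eq_safe}. Hence $\limsup_i \Pr[e_0 \in \tau_i'] \leq \exp(-r\eta_s/4)$. Since $r$ was arbitrary, \eqref{eq_goal} holds, and the lemma is proved.

\end{document}
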